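# Variational construction of vortex molecules and vortex crystals in a type-1.5 superconductor

Claude

*Autonomous unpublished manuscript*

We study the planar Ginzburg–Landau energy of two condensates coupled through the magnetic field, when the penetration depth lies between the two coherence lengths. Babaev and Speight predicted that in this regime vortices bind into non-symmetric molecules and lattice clusters. We prove that the energy has a minimizer in every degree, throughout the regime. If the second condensate is weak, no minimizer of degree at least two is radial. In the same limit we construct stable clusters of $N$ simple vortices, compute their bond length and binding energy, and show that they converge to a piece of the triangular lattice. If moreover the first condensate is strongly of type II, all minimizers of degree $N$ have this form. The method is a gluing procedure based on the competition between two exponentials, as introduced by Berti and Bolle for homoclinic orbits.

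*MSC: 35Q56, 35J50, 82D55.*

## 1 Introduction

This paper deals with the two-component Ginzburg–Landau system
$$-D_A\cdot D_A\phi_\nu=\frac{m_\nu^2}{2}(1-|\phi_\nu|^2)\phi_\nu\quad(\nu=1,2),\qquad -\nabla^\perp B=j_1+\epsilon j_2, \tag{1.1}$$
where $\phi_\nu:\mathbb R^2\to\mathbb C$, $A:\mathbb R^2\to\mathbb R^2$, $D=D_A=\nabla-iA$, $B=\operatorname{curl}A$ and $\nabla^\perp=(-\partial_2,\partial_1)$. The currents are $j_\nu=j(\phi_\nu,A)=\langle i\phi_\nu,D\phi_\nu\rangle$, with $\langle z,z'\rangle=\operatorname{Re}\bar zz'$. The parameters $m_1=\kappa$, $m_2=m$ and $\epsilon$ are positive. Solutions $U=(\phi_1,\phi_2,A)$ of (1.1) are the critical points of
$$E(U)=G(\phi_1,A)+\epsilon F_2(\phi_2,A),\qquad G(\phi_1,A)=\frac12\int B^2+F_1(\phi_1,A),$$
where
$$F_\nu(\phi,A)=\int\frac12|D_A\phi|^2+\frac{m_\nu^2}{8}(1-|\phi|^2)^2 .$$
Up to scaling, this is the general model of two condensates without Josephson coupling [4]. The functional $G$ is the usual one-component energy.

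Let $\mathcal C$ be the set of $H^1_{loc}$ triples of finite energy. Fix a smooth cut-off $\chi$, equal to $1$ on the unit disc $\mathbb D_1$ and supported in $\mathbb D_2$. Each $U\in\mathcal C$ has an integer degree
$$\deg U=\lim_{L\to\infty}\frac1{2\pi}\int\chi(x/L)B .$$
We call $I_n$ the infimum of $E$ in degree $n$. A *ground state* is a configuration which attains it.

Linearizing (1.1) at the vacuum gives the decay exponents $\kappa$ and $m$ for the two densities, and $M=\sqrt{1+\epsilon}$ for the magnetic field. The relative phase of $\phi_1$ and $\phi_2$ is massless. Our standing hypothesis is
$$m<M<\kappa. \tag{S1}$$

With one condensate there are only two exponents. Vortices are then expected to merge if $\kappa<1$ (type I) and to repel if $\kappa>1$ (type II), while for $\kappa=1$ they do not interact [11]. Gustafson and Sigal [7] determined the stability of the radial vortices, and Rivière [18] described the minimizers for large $\kappa$. Non-radial solutions were constructed for $\kappa>1$ by Ting and Wei [23], but not as minimizers.

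The case (S1) was singled out by Babaev and Speight [4] and named "type 1.5" in the experimental paper [15]. According to [4], vortices should attract at long range and repel at short range. The preferred states should then be non-symmetric "vortex molecules", and many vortices should form lattice clusters with a spacing fixed by the interaction. This picture is supported by point-source asymptotics [21] and by many computations, see [3], [5] and, for related models, [22]. As far as we know it has not been proved for any value of the parameters, even in degree two. The rigorous study of compound vortices in [2] concerns a model without magnetic field.

The triangular Abrikosov lattice has been studied through the renormalized Coulomb energy of Sandier and Serfaty [20], with recent progress in [16], [17]. There the points repel and their density is prescribed. Here nothing confines the vortices, and they must select the spacing as well as the lattice.

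To state the first result, let $V$ be a radial vortex of degree one (subsection 2.1) and set $H_N=\lfloor 3N-\sqrt{12N-3}\rfloor$. Formula (2.7) defines, in terms of $V$, a length and an energy which satisfy, as $\epsilon\to0$,
$$d_\epsilon=\frac{|\log\epsilon|}{1-m}+O(1),\qquad \delta_\epsilon\asymp\epsilon^{1/(1-m)}|\log\epsilon|^{-1/2}.$$
We say that $U$ is *stable* if it minimizes $E$ among all the triples whose pair $(\phi_1,A)$ is close enough in $L^2$ to that of $U$. No restriction is put on $\phi_2$.

**Theorem 1** *Let $0<m<1<\kappa$ and $N\ge2$. For all small $\epsilon$, system (1.1) has a stable solution $U_\epsilon$ of degree $N$ such that, as $\epsilon\to0$:*

- *$\phi_1$ and $\phi_2$ have exactly $N$ zeros each, all of degree one. Those of $\phi_2$ lie at distance $o(1)$ from the zeros $z_1,\dots,z_N$ of $\phi_1$.*
- *After a rigid motion, the points $z_k/d_\epsilon$ lie at distance $o(1)$ from $N$ distinct points of the unit triangular lattice. Exactly $H_N$ pairs satisfy $|z_k-z_l|=d_\epsilon+o(1)$.*
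- *$E(U_\epsilon)=NE(V)-(H_N+o(1))\,\delta_\epsilon$.*

The remaining results concern ground states.

- Under (S1) alone, ground states exist in every degree (*theorem 2*).
- If $\epsilon<\epsilon_*(\kappa)$, none of degree $|N|\ge2$ is radial (*theorem 3*).
- If $\kappa\ge\kappa_N$ and $\epsilon$ is small, every ground state of degree $N$ has the properties listed in theorem 1 (*theorem 4*).

**Remark 1** **(i)** Theorems 2 and 3 give molecules of all degrees for one fixed open set of parameters. In theorems 1 and 4 the smallness of $\epsilon$ depends on $N$, and we claim no crystallization as $N\to\infty$ for fixed $\epsilon$.

**(ii)** Theorem 4 is the only place where $\kappa$ must be large, and the only one where [18] is used.

**(iii)** Models with a Josephson term are not treated.

The starting point is the work of Berti and Bolle [6] on homoclinics to a saddle-saddle equilibrium with exponents $\lambda_1>\lambda_2$. They glue bumps and reduce the action to a function of the distances between them. Two exponentials of opposite signs appear, and the slower one has the smaller coefficient. The forces therefore balance at a finite distance, of the form $(\lambda_1-\lambda_2)^{-1}\log(\text{ratio of the coefficients})$. If that ratio is large, the reduction is still valid at this distance. We apply this mechanism with $(\lambda_1,\lambda_2)=(M,m)$ and a ratio of order $1/\epsilon$. The well has width $O(1)$ and sits at distance $d_\epsilon\to\infty$, so that the vortices behave like the sticky discs of Heitmann and Radin [10].

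The new obstacle is the massless phase, because of which the Hessian has no spectral gap. We replace its inversion by a nonlinear inequality, lemma 5. Its proof divides by the vortex, an idea of Mironescu [14]. In theorem 2 the bumps are unknown ground states, which may be degenerate and may decay slowly. There we average over their orientations, as Lieb and Thirring did for van der Waals forces [12], and we compare the two exponentials through weighted integrals.

Section 2 contains the reduction and the proof of theorem 1. In section 3 the smallness of $\epsilon$ is dropped and theorem 2 is proved. Theorems 3 and 4 are in section 4. Three technical lemmas are proved in the appendix.

## 2 Finite dimensional reduction

We write $\epsilon_1=1$, $\epsilon_2=\epsilon$ and $\sigma_\nu=1-|\phi_\nu|^2$. Polar coordinates are $(r,\vartheta)$, and $\Gamma_\tau=\frac1{2\pi}K_0(\tau r)$ is the Green function of $-\Delta+\tau^2$.

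A configuration is *normalized* if $|\phi_\nu|\le1$. The truncation $\phi\mapsto\phi/\max(1,|\phi|)$ lowers the energy of any other configuration and preserves the degree. In the sequel "solution" means normalized solution of finite energy.

Given $y\in\mathbb R^2$, we can choose the gauge in which $\operatorname{div}A=0$, $\|\nabla A\|_2=\|B\|_2$ and $A$ has zero mean on $\mathbb D_1(y)$. In this gauge, elliptic estimates bound a minimizer of $F_\nu(\cdot,A)$ in $H^2(\mathbb D_L(y))$, and a solution of (1.1) in $C^k(\mathbb D_L(y))$. The bounds depend only on $L$, $k$, $\|B\|_2$ and upper bounds for the parameters.

In both cases $\sigma_\nu\to0$ at infinity, and for solutions $B$ and $D\phi_\nu$ tend to $0$ as well. Near infinity $A=\nabla\arg\phi_\nu-j_\nu/|\phi_\nu|^2$ with $j_\nu\in L^2$. Hence the degree is the winding number of either $\phi_\nu$ on large circles.

Solutions satisfy $\operatorname{div}j_\nu=0$ and
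$$(-\Delta+m_\nu^2)\sigma_\nu=s_\nu:=2|D\phi_\nu|^2+m_\nu^2\sigma_\nu^2,\qquad(-\Delta+M^2)B=\mu:=\mu_1+\epsilon\mu_2, \tag{2.1}$$
where $\mu_\nu=\operatorname{curl}j_\nu+B=2\langle iD_1\phi_\nu,D_2\phi_\nu\rangle+B\sigma_\nu$. Thus $\sigma_\nu=\Gamma_{m_\nu}*s_\nu$ and $B=\Gamma_M*\mu$.

We glue configurations by the product $UU'=(\phi_1\phi_1',\phi_2\phi_2',A+A')$, under which degrees add.

**Lemma 1** *If $U$ and $U'$ are solutions, then*
$$E(UU')-E(U)-E(U')=\int BB'+\sum_\nu\epsilon_\nu\int\Big(j_\nu\cdot j_\nu'-\frac14s_\nu\sigma_\nu'+\frac{m_\nu^2}8\sigma_\nu^2\sigma_\nu'^2\Big). \tag{2.2}$$

*Proof.* We drop the index $\nu$ on the fields. Since $\bar\phi D\phi=-\frac12\nabla\sigma+ij$, for any two normalized configurations the component $\nu$ contributes $\epsilon_\nu$ times
$$\int j\cdot j'+\frac14\nabla\sigma\cdot\nabla\sigma'-\frac12\sigma'|D\phi|^2-\frac12\sigma|D\phi'|^2+\frac{m_\nu^2}8\sigma\sigma'(2-2\sigma-2\sigma'+\sigma\sigma'). \tag{2.3}$$
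For solutions, (2.1) gives
$$\int s\sigma'=\int s'\sigma=\int\nabla\sigma\cdot\nabla\sigma'+m_\nu^2\sigma\sigma'.$$
Substituting $2|D\phi|^2=s-m_\nu^2\sigma^2$ in (2.3), and likewise for $\phi'$, we obtain (2.2). ∎

In the rest of this section $0<m<1<\kappa$ and $N$ are fixed and $\epsilon$ is small. The positive constants $c,C$ do not depend on $\epsilon$.

### 2.1 The radial vortex

A pair is *radial* of degree $n$ if, up to a translation and a gauge transformation, it has the form $(f(r)e^{in\vartheta},(n-b(r))\nabla\vartheta)$ with $b(0)=n$. An *$n$-vortex* is a minimizer of $G$ among the pairs of this form, with $f\ge0$. For $n\ge1$ it exists, $0<f<1$, and $b$ decreases from $n$ to $0$ (see [7]).

Given a pair $v=(u,A)$ and a variation $w=(\xi,a)$, we set
$$\|w\|_v^2=\int|D\xi|^2+|\nabla a|^2+|w|^2,\qquad Q_v(w)=d^2G(v)[w,w]+\int(\operatorname{div}a-\langle iu,\xi\rangle)^2 .$$
We use the following result of Gustafson and Sigal [7, Theorem 1].

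- **(GS)** If $v$ is a $1$-vortex, then $Q_v(w)\ge c\|w\|_2^2$ for all $w$ which satisfy $\operatorname{div}a=\langle iu,\xi\rangle$ and are $L^2$-orthogonal to the translation modes $(e\cdot Du,Be^\perp)$, $e\in\mathbb R^2$. If $\kappa>1$ and $n\ge2$, the Hessian of $G$ at an $n$-vortex has a negative eigenvalue.

Let $V=(f_1e^{i\vartheta},f_2e^{i\vartheta},(1-b)\nabla\vartheta)$ minimize $E$ among the triples of this form with $b(0)=1$. It exists by the direct method, and we may take $0\le f_\nu,b\le1$. It solves (1.1), that is
$$\Delta f_\nu=\frac{b^2}{r^2}f_\nu-\frac{m_\nu^2}2\sigma_\nu f_\nu,\qquad B=-\frac{b'}r,\qquad B'=-(f_1^2+\epsilon f_2^2)\frac br. \tag{2.4}$$

**Lemma 2** *The vortex $V$ has the following properties.*

*(i) Every sequence $\epsilon\to0$ has a subsequence along which $V$ converges in $C^\infty_{loc}$ and $(\phi_1,A)$ tends to a $1$-vortex. Moreover $f_\nu\ge c\min(r,1)$.*

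*(ii) For some $\gamma>1$ independent of $\epsilon$,*
$$b+|B|+|D\phi_1|+\sigma_1\le Ce^{-0.9r},\qquad|D\phi_2|+\sigma_2\le Ce^{-0.9mr},$$
$$|\mu|+|j_1-j_2|+\sigma_1+s_1\le Ce^{-\gamma r}.$$

*(iii) The function*
$$\theta(r)=\frac2{f_2(r)^2}\int_0^rf_2^2\,b\,\frac{dt}t$$
*satisfies $0<\theta\le1$ and has a limit $\theta_\infty$. For $r\ge1$ we have $\theta\le1-c$ and $|\theta-\theta_\infty|+|\theta'|\le Ce^{-0.9mr}$.*

Lemma 2 is proved in the appendix.

### 2.2 Approximate solutions

For $Z=(z_1,\dots,z_N)$ let $R=R(Z)=\min_{k\ne l}|z_k-z_l|$. We write $(u_k,\psi_k,A_k)=V(\cdot-z_k)$ and
$$V_Z=(u_Z,\psi_Z,A_Z)=\Big(\prod u_k,\ \prod\psi_k,\ \sum A_k\Big),\qquad v_Z=(u_Z,A_Z).$$
Let $W(d)$ be the quantity (2.2) for two copies of $V$ at distance $d$. All the errors will be measured by
$$\eta(d)=e^{-6d/5}+\epsilon e^{-6md/5}.$$

**Lemma 3** *We have*
$$E(V_Z)=NE(V)+\sum_{k<l}W(|z_k-z_l|)+O(\eta(R)), \tag{2.5}$$
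$$W(d)=d^{-1/2}\Big[\alpha e^{-Md}(1+o(1))-\epsilon\beta e^{-md}(1+o(1))\Big], \tag{2.6}$$
*where $o(1)\to0$ as $d\to\infty$, uniformly in $\epsilon$. The coefficients are*
$$\alpha=\frac{\big(\int\mu\,e^{Mx_1}\big)^2}{M^2\sqrt{8\pi M}},\qquad\beta=\frac{\big(\int s_2\,e^{mx_1}\big)^2}{4\sqrt{8\pi m}},$$
*and they satisfy $c\le\alpha,\beta\le C$.*

*Proof.* As in (2.3), the energy density of $V_Z$ is a polynomial in the quantities $B,\sigma_\nu,\nabla\sigma_\nu,j_\nu,|D\phi_\nu|^2$ of the single vortices. The monomials which involve one or two vortices give the first two terms of (2.5). For three distinct centres, the sum of the distances from any point is at least $3R/2$. By lemma 2 (ii), the other monomials therefore contribute $O(\eta(R))$.

By the second equation in (1.1) and by (2.1),
$$\int BB'+j_1\cdot j_1'+\epsilon j_2\cdot j_2'=\frac1{M^2}\int\mu B'+\frac\epsilon{M^2}\int(j_1-j_2)\cdot(j_1'-j_2'),$$
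where primes refer to the second copy. Fix $1<\gamma'<\gamma$. Lemmas 1 and 2 give
$$W(d)=\frac1{M^2}(\mu*\mu*\Gamma_M)(d)-\frac\epsilon4(s_2*s_2*\Gamma_m)(d)+O\big(e^{-\gamma'd}+\epsilon e^{-1.7md}\big).$$
Now $\Gamma_\tau(d)\sim(8\pi\tau d)^{-1/2}e^{-\tau d}$ and $\Gamma_\tau(de_1-x)/\Gamma_\tau(d)\to e^{\tau x_1}$. If $g$ is radial and decays with an exponent larger than $\tau$, it follows that
$$(g*\Gamma_\tau)(d)=\Gamma_\tau(d)\Big(\int g\,e^{\tau x_1}+o(1)\Big).$$
This proves (2.6) and the upper bounds on $\alpha,\beta$.

For the lower bounds, note that $\mu_\nu=-(b\sigma_\nu)'/r$ and that the angular mean of $e^{Mx_1}$ increases with $r$. An integration by parts gives $\int\mu_\nu e^{Mx_1}\ge2\pi$. Finally $\int s_2e^{mx_1}\ge m^2\int\sigma_2^2\ge c$. ∎

The two forces in (2.6) balance at the distance $d_\epsilon$, where the well has depth $\delta_\epsilon$:
$$d_\epsilon=\frac1{M-m}\log\frac{M\alpha}{\epsilon m\beta},\qquad\delta_\epsilon=(1-m)\,\epsilon\beta\,d_\epsilon^{-1/2}e^{-md_\epsilon}. \tag{2.7}$$

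### 2.3 The energy near the approximate solutions

We show that no configuration near the family $\{V_Z\}$ does appreciably better than the family itself. For $v=(\phi_1,A)$ put
$$v^\varphi=(e^{i\varphi}\phi_1,A+\nabla\varphi),\qquad\operatorname{dist}(v,Z)=\inf_\varphi\|v^\varphi-v_Z\|_2 .$$
Given $r_0$ small and $R_0$ large, both independent of $\epsilon$, we define
$$\mathcal N=\{U\in\mathcal C\ |\ \operatorname{dist}(v,Z)<r_0\text{ for some }Z\text{ with }R(Z)>R_0+2\}.$$
The elements of $\mathcal N$ have degree $N$, since an $L^2$ change of $A$ does not affect the degree. Truncation maps $\mathcal N$ into itself.

**Lemma 4** *Let $U\in\mathcal N$ be normalized. There are $Z$ with $R(Z)>R_0$ and a gauge such that $w=(\xi,a)=v-v_Z$ satisfies $\|w\|_{v_Z}<\infty$ and*
$$G(v)\ge G(v_Z)+dG(v_Z)w+c\|w\|_{v_Z}^2 .$$

This is the usual consequence of (GS), compare [8]. The proof is in the appendix.

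The second condensate needs a different argument. In the next lemma $\psi$ is not assumed to be close to $\psi_Z$.

**Lemma 5** *Let $R(Z)\ge R_0$, $|\psi|\le1$ and $F_2(\psi,A_Z)<\infty$. Set*
$$g=|\psi|^2-|\psi_Z|^2,\qquad\hat\jmath=j(\psi,A_Z)-j(\psi_Z,A_Z).$$
*Then*
$$F_2(\psi,A_Z)\ge F_2(\psi_Z,A_Z)+c\big(\|\hat\jmath\|_2^2+\|g\|_2^2\big)-Ce^{-6mR/5}.$$

*Proof.* Points have zero capacity. Using logarithmic cut-offs, we can approximate $\psi$ in $H^1$ by pointwise convex combinations of $\psi$ and $\psi_Z$ which equal $\psi_Z$ near each $z_k$. The inequality passes to the limit. We may thus assume that $\zeta=\psi/\psi_Z$ equals $1$ near the $z_k$. Then $\zeta$ is bounded and $\nabla\zeta\in L^2$.

Put $\rho_k=|\psi_k|$, $\rho=\prod\rho_k$, $q_k=(b\nabla\vartheta)(\cdot-z_k)$ and $q=\sum q_k$. We have $D\psi_Z=(\nabla\log\rho+iq)\psi_Z$, and so
$$\hat\jmath=gq+\rho^2\langle i\zeta,\nabla\zeta\rangle. \tag{2.8}$$
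Expanding and integrating by parts,
$$F_2(\psi,A_Z)-F_2(\psi_Z,A_Z)=\int\frac12\rho^2|\nabla\zeta|^2+\rho^2q\cdot\langle i\zeta,\nabla\zeta\rangle+\frac{m^2}8g^2+\frac12Sg, \tag{2.9}$$
where $S=-\Delta\rho/\rho+|q|^2-\frac{m^2}2(1-\rho^2)$. By (2.4),
$$S=\sum_{k\ne l}(q_k\cdot q_l-\nabla\log\rho_k\cdot\nabla\log\rho_l)+\frac{m^2}2\Big(\sum_k(1-\rho_k^2)-(1-\rho^2)\Big).$$
Let $\omega=\sum_{k\ne l}e^{-0.9m(|x-z_k|+|x-z_l|)}$. Lemma 2 gives
$$|S|\le C\omega/\rho,\qquad|q|\le C/\rho,\qquad\|\omega\|_2+\|\omega/\rho\|_{3/2}\le Ce^{-0.8mR}. \tag{2.10}$$

We next build an approximate stream function for $\rho^2q$. Let $\theta_k$ and $\chi_k$ be the translates of $\theta$ and $\chi$ by $z_k$, and set
$$\Theta=\theta_\infty+\sum_k(\theta_k-\theta_\infty)\Big(1-\sum_{l\ne k}\chi_l\Big).$$
On $\mathbb D_1(z_k)$ we have $\Theta=\theta_k\in(0,1]$. Everywhere $|\Theta-\theta_k|\le C\sum_{l\ne k}e^{-0.9m|x-z_l|}$. If $R_0$ is large, it follows that $|\Theta|\le1-c$ on $\Omega=\mathbb R^2\setminus\bigcup\mathbb D_1(z_k)$.

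The definition of $\theta$ means that $q_k=\theta_k\nabla^\perp\log\rho_k+\frac12\nabla^\perp\theta_k$. Therefore $\rho^2q=\frac12\nabla^\perp(\rho^2\Theta)+\rho^2Y$, with
$$Y=\sum_k(\theta_k-\Theta)\nabla^\perp\log\rho_k+\frac12\nabla^\perp\sum_{k\ne l}(\theta_k-\theta_\infty)\chi_l,\qquad|Y|\le C\omega .$$
We insert this in (2.9) and integrate by parts, using
$$\operatorname{curl}\langle i\zeta,\nabla\zeta\rangle=2(|\partial\zeta|^2-|\bar\partial\zeta|^2),\qquad|\nabla\zeta|^2=2(|\partial\zeta|^2+|\bar\partial\zeta|^2).$$
The cut-off $\chi(x/L)$ shows that there is no contribution from infinity, because $\nabla\zeta\in L^2$. By (2.8), the right-hand side of (2.9) becomes
$$\mathcal X+\int Y\cdot(\hat\jmath-gq)+\frac12Sg, \tag{2.11}$$
where
$$\mathcal X=\int\rho^2\big[(1-\Theta)|\partial\zeta|^2+(1+\Theta)|\bar\partial\zeta|^2\big]+\frac{m^2}8g^2\ \ge\ c\Big(\int\rho^2|\bar\partial\zeta|^2+\int_\Omega|\nabla\zeta|^2+\int g^2\Big).$$

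We claim that $\|\hat\jmath\|_2^2\le C\mathcal X$. On $\Omega$ this follows from (2.8), since $|\zeta|+|q|\le C$ there.

Near $z_k$, use a complex coordinate $z$ centred at $z_k$, and let $\zeta_0$ be the mean of $\zeta$ on $\mathbb D_2\setminus\mathbb D_1$. Then $|\zeta_0|\le C$. The Poincaré inequality and the identity $|\zeta|^2-1=g/\rho^2$ give
$$\|\zeta-\zeta_0\|^2_{L^2(\mathbb D_2\setminus\mathbb D_1)}+(1-|\zeta_0|^2)^2\le C\mathcal X .$$
The function $y=\chi z(\zeta-\zeta_0)$ has compact support, so that $\|\nabla y\|_2^2=4\|\bar\partial y\|_2^2\le C\mathcal X$. As $\psi_Z/z$ is bounded in $C^1(\mathbb D_1)$, the function $\tilde\psi=\psi-\zeta_0\psi_Z$ satisfies $\|\tilde\psi\|^2_{H^1(\mathbb D_1)}\le C\mathcal X$. The claim now follows from
$$\hat\jmath=\langle i\psi,D\tilde\psi\rangle+\langle i\tilde\psi,\zeta_0D\psi_Z\rangle+(|\zeta_0|^2-1)\,j(\psi_Z,A_Z).$$

Since $|g|\le1$, we also have $\|g\|_3\le C\mathcal X^{1/3}$. By (2.10) and Young's inequality, the integral in (2.11) is at most
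$$Ce^{-0.8mR}(\mathcal X^{1/2}+\mathcal X^{1/3})\le\tfrac12\mathcal X+Ce^{-6mR/5}$$
in absolute value. The lemma follows. ∎

**Lemma 6** *Let $U\in\mathcal N$ be normalized, and let $Z,w$ be given by lemma 4. Then*
$$E(U)\ge NE(V)+\sum_{k<l}W(|z_k-z_l|)-C\eta(R)+c\|w\|^2_{v_Z}+c\epsilon\big\||\phi_2|^2-|\psi_Z|^2\big\|_2^2 .$$

*Proof.* Since $a\in L^2$, the energy $F_2(\phi_2,A_Z)$ is finite, and
$$F_2(\phi_2,A_Z+a)\ge F_2(\phi_2,A_Z)-\int a\cdot j(\phi_2,A_Z).$$
We apply lemma 5 and absorb the term $\int a\cdot\hat\jmath$. This gives
$$F_2(\phi_2,A)\ge F_2(\psi_Z,A_Z)-\int a\cdot j(\psi_Z,A_Z)-C\|a\|_2^2+c\|g\|_2^2-Ce^{-6mR/5}.$$
Multiply by $\epsilon$ and add the inequality of lemma 4. For small $\epsilon$ the term $C\epsilon\|a\|_2^2$ is absorbed. As $V$ solves (1.1), the terms linear in $w$ add up to $\int\langle S_1,\xi\rangle+S_2\cdot a$, where
$$S_1=-\sum_{k\ne l}Du_k\cdot Du_l\prod_{n\ne k,l}u_n+\frac{\kappa^2}2\Big(\sum_k\sigma_{1,k}-1+|u_Z|^2\Big)u_Z,$$
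$$S_2=\sum_{\nu,k}\epsilon_\nu\,j_{\nu,k}\Big(1-\prod_{l\ne k}(1-\sigma_{\nu,l})\Big).$$
Here the indices $k,l$ refer to the single vortices. After expansion, each term contains decaying factors from two different vortices. Hence
$$\|S_1\|_2+\|S_2\|_2\le C(e^{-0.8R}+\epsilon e^{-0.8mR}),$$
and the square of this bound is at most $C\eta(R)$. We conclude by Young's inequality and (2.5). ∎

### 2.4 Minima of the reduced energy and proof of theorem 1

A *packing* is a finite subset of the plane whose mutual distances are at least $1$. A *contact* is a pair at distance $1$. We use the theorems of Harborth [9] and of Heitmann and Radin [10].

- **(HR)** The largest number of contacts in a packing of $N$ points is $H_N$. A packing which attains it is congruent to a subset of the unit triangular lattice.

*Proof of theorem 1.* Put $W_\pm=W\pm C\eta$, with $C$ as in (2.5) and lemma 6. These functions also satisfy (2.6). We take $R_0$ so large that the factors $1+o(1)$ lie in $[1/2,2]$ for $d\ge R_0$. For $d=d_\epsilon+s$,
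$$\frac{W_\pm(d)}{\delta_\epsilon}=\sqrt{\frac{d_\epsilon}d}\ \frac{(m/M)e^{-Ms}(1+o(1))-e^{-ms}(1+o(1))}{1-m}.$$
Therefore, if $\epsilon\to0$, $d\ge R_0$ and $d-d_\epsilon\to s\in[-\infty,+\infty]$, then
$$\frac{W_\pm(d)}{\delta_\epsilon}\to\Phi(s):=\frac{me^{-s}-e^{-ms}}{1-m},\qquad\Phi(-\infty)=+\infty,\quad\Phi(+\infty)=0. \tag{2.12}$$
We have $\Phi\ge-1$, with equality only at $s=0$. Choosing for $Z$ an optimal packing dilated by $d_\epsilon$, we get
$$\inf_{\mathcal N}E\le NE(V)-(H_N+o(1))\delta_\epsilon. \tag{2.13}$$

Now take any sequence $\epsilon\to0$ and normalized configurations $U\in\mathcal N$ with $E(U)\le\inf_{\mathcal N}E+\epsilon\delta_\epsilon$. Let $Z,w$ be as in lemma 4. Along a subsequence, $|z_k-z_l|-d_\epsilon\to s_{kl}$ and $|z_k-z_l|/d_\epsilon\to\ell_{kl}$, infinite limits being allowed. Lemma 6, (2.12) and (2.13) give
$$\sum_{k<l}\Phi(s_{kl})\le-H_N .$$
No $s_{kl}$ equals $-\infty$, so all $\ell_{kl}\ge1$. At least $H_N$ of the $s_{kl}$ are finite, so the graph of the pairs with $\ell_{kl}=1$ has at least $H_N$ edges.

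After rescaling and translation, each connected component of this graph converges, along a subsequence, to a packing. If there were several components, we could place these packings far apart and slide one until it touches another. This would produce more than $H_N$ contacts. Hence the graph is connected and has exactly $H_N$ edges, and $s_{kl}=0$ on each edge. By (HR), a translate of $Z/d_\epsilon$ converges to a piece of a triangular lattice. Going back to lemma 6, we find
$$E(U)=NE(V)-(H_N+o(1))\delta_\epsilon,\qquad\|w\|_{v_Z}^2+\epsilon\big\||\phi_2|^2-|\psi_Z|^2\big\|_2^2=o(\delta_\epsilon)=o(\epsilon). \tag{2.14}$$

In particular, once $\epsilon$ is small, all these almost minimizers satisfy
$$R(Z)\ge d_\epsilon/2>R_0+2,\qquad\operatorname{diam}Z\le Nd_\epsilon,\qquad\|w\|_{v_Z}\le r_0/2.$$
Fix such an $\epsilon$ and a normalized minimizing sequence in $\mathcal N$. After translations and gauge transformations it is bounded in $H^1_{loc}$, and we may assume that the corresponding $Z$ converge. By the three inequalities above, a weak limit $U_\epsilon$ belongs to $\mathcal N$. By lower semicontinuity it minimizes $E$ there. Since $\mathcal N$ is open for the $L^2$ distance on $(\phi_1,A)$, $U_\epsilon$ is a stable solution.

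It remains to locate the zeros. The functions $|\phi_1|^2-|u_Z|^2$ and $|\phi_2|^2-|\psi_Z|^2$ are bounded in $C^3$ and tend to $0$ in $L^2$ by (2.14). So they tend to $0$ in $C^2$. By lemma 2 (i), every zero of $\phi_\nu$ is at distance $o(1)$ from some $z_k$, and $|\phi_\nu|^2$ is uniformly convex on a fixed disc around $z_k$. This disc contains at most one zero, which is nondegenerate and so has degree $\pm1$. The total degree is $N$. Hence each disc contains exactly one zero, of degree one. ∎

The proof shows that the conclusions of theorem 1 hold for every minimizer of $E$ on $\mathcal N$.

## 3 Relaxing the smallness assumption

In this section $\epsilon$ is arbitrary.

**Theorem 2** *Assume (S1). Then $I_N$ is attained for every $N\in\mathbb Z$. Moreover $I_{n+n'}<I_n+I_{n'}$ for all nonzero $n,n'$.*

### 3.1 Attraction between possibly degenerate solutions

For a general solution we have no expansion like (2.6). To compare the two exponents, fix $\tau$ with $m<\tau<M$. Let $\mathcal W$ be the set of bounded positive radial functions $h$ such that $\log h$ is $\tau$-Lipschitz. This set is preserved by convolution with a nonzero, nonnegative, radial $L^1$ function.

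A bar denotes the average of a function, or of a vector field, over the rotations about the origin. Constants may now depend on the solutions, but not on $h$.

**Lemma 7** *Let $U$ be a solution of degree $n\ne0$, and let $P=|\bar B|+|\bar\jmath_1|+|\bar\jmath_2|$. For all $h\in\mathcal W$ and $\delta>0$,*
$$h(0)+\int Ph\le C\int s_2h,\qquad\int Ph\le\delta\int\sigma_2h+C_\delta h(0). \tag{3.1}$$

*Proof.* The function $\phi_2$ has a zero, so $s_2\not\equiv0$. On any fixed disc $h$ is comparable to $h(0)$. Hence $h(0)\le C\int s_2h$.

Let $e=B^2+s_1+s_2\in L^1$. We first prove that
$$\int eh\le C\int s_2h. \tag{3.2}$$
Multiply the equations (2.1) for $B$ and $\sigma_1$ by $Bh$ and $\sigma_1h$ respectively. Since $|\nabla h|\le\tau h$, $\tau<M<\kappa$ and $|\mu|\le Ce$, we obtain
$$\int(|\nabla B|^2+B^2+|\nabla\sigma_1|^2+\sigma_1^2)h\le C\int e\,(|B|+\sigma_1)h .$$
Moreover
$$|D\phi_1|^2=|j_1|^2+\tfrac14|\nabla\sigma_1|^2+\sigma_1|D\phi_1|^2,\qquad|j_1|\le|\nabla B|+\epsilon|D\phi_2|.$$
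Hence $\int eh\le C\int s_2h+C\int e(|B|+\sigma_1)h$. Outside a large disc, the last term is absorbed by the left-hand side. On that disc it is at most $Ch(0)$. This proves (3.2).

We apply (3.2) to the weight $\Gamma_\kappa*h$. As $\Gamma_\kappa\le\Gamma_m$,
$$\int\sigma_1h=\int s_1(\Gamma_\kappa*h)\le C\int s_2(\Gamma_m*h)=C\int\sigma_2h. \tag{3.3}$$
The function $t=\sum_\nu\sigma_\nu|D\phi_\nu|$ satisfies $t\le Ce$, and $t=o(\sigma_1+\sigma_2)$ at infinity. By (3.2) and (3.3), the inequalities (3.1) hold with $t$ in place of $P$. It is therefore enough to show that
$$\int Ph\le C\int th+Ch(0). \tag{3.4}$$

Choose $L$ such that $|\phi_\nu|\ge1/2$ for $r\ge L$, and put $T=\bar t+\mathbf 1_{\mathbb D_L}$. For $r\ge L$ we have $j_\nu=\nabla\arg\phi_\nu-A+O(t)$. The two fields $\nabla\arg\phi_\nu-A$ have the same circulation $2\pi n-\int_{\mathbb D_r}B$ on the circle of radius $r$. This is why the massless phase disappears in the average.

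Let $X$ be a smooth, rotation invariant, azimuthal field such that
$$X=\Big(n-\frac1{2\pi}\int_{\mathbb D_r}B\Big)\nabla\vartheta\qquad\text{for }r\ge L.$$
The field $\bar\jmath_\nu$ is smooth, rotation invariant and divergence free, so it is azimuthal. It follows that $\bar\jmath_\nu=X+O(T)$. Also $\operatorname{curl}X+\bar B$ is smooth and vanishes for $r\ge L$. By (1.1),
$$\Delta X=\nabla^\perp\operatorname{curl}X=\bar\jmath_1+\epsilon\bar\jmath_2+O(T)=M^2X+O(T).$$
Since $X$ is bounded, $|X|+|\nabla X|\le CK*T$ with $K=\Gamma_M+|\nabla\Gamma_M|$. Thus $P\le C(T+K*T)$. Finally $K*h\le Ch$, because $\tau<M$. This gives (3.4). ∎

**Lemma 8** *Let $U,U'$ be solutions of nonzero degrees. After suitable rotations and a translation, $E(UU')<E(U)+E(U')$.*

*Proof.* Rotate $U$ and $U'$ independently, translate the second by $y$, and call $\mathcal I(y)$ the average of (2.2) over the two rotations. Since $m_\nu^2\sigma_\nu^2\le s_\nu$ and $0\le\sigma_\nu'\le1$,
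$$\mathcal I\le C\,P*P'-\frac\epsilon8\,\bar s_2*\bar\sigma_2' .$$
Here $P,P'\in L^1$, by lemma 7 with $h=1$. For $h\in\mathcal W$ put
$$\Lambda=\int(\bar s_2*\bar\sigma_2')h=\int(\bar\sigma_2*\bar s_2')h .$$
The two integrals agree, because both convolutions equal $\bar s_2*\bar s_2'*\Gamma_m$.

We apply the first inequality in (3.1) to $U$ with the weight $\bar\sigma_2'*h$, and to $U'$ with the weight $\bar\sigma_2*h$. This gives
$$\int\sigma_2'h\le C\Lambda,\qquad\int P'(\bar\sigma_2*h)\le C\Lambda. \tag{3.5}$$
Next we apply the second inequality to $U$ with the weight $P'*h$, and then to $U'$ with the weight $h$:
$$\int(P*P')h\le\delta\int P'(\bar\sigma_2*h)+C_\delta\int P'h\le C(\delta+C_\delta\delta')\Lambda+C_\delta C_{\delta'}h(0).$$
Choosing first $\delta$ and then $\delta'$ small, and using (3.5) again, we get
$$\int\mathcal Ih\le-c\int\sigma_2'h+Ch(0).$$
Take $h=\min(e^{\tau r},L)$ and let $L\to\infty$. Then $h(0)=1$, while $\int\sigma_2'h\to\infty$ because $\sigma_2'=\Gamma_m*s_2'$ and $\tau>m$. So $\mathcal I$ is negative somewhere. ∎

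### 3.2 Minimizing sequences and proof of theorem 2

The next lemma is a form of concentration-compactness [13]. It is proved in the appendix.

**Lemma 9** *We have $I_{n+n'}\le I_n+I_{n'}$. Consider a minimizing sequence of degree $N\neq0$ in which each $\phi_\nu$ minimizes $F_\nu(\cdot,A)$. Along a subsequence there are $L>0$ and points $y_1,\dots,y_p$, whose mutual distances tend to infinity, such that:*

- *$|\phi_1|>1/2$ outside the discs $\mathbb D_L(y_k)$.*
- *In suitable gauges, $U(\cdot+y_k)$ converges to a ground state $U^k$ of degree $n_k\ne0$. The convergence is weak in $H^2_{loc}$ for $\phi_\nu$ and weak in $H^1_{loc}$ for $A$.*
- *$\sum n_k=N$ and $\sum I_{n_k}=I_N$.*

*The same statements hold for the functional $G$.*

*Proof of theorem 2.* The vacuum attains $I_0=0$. Let $N\ne0$. Replacing $\phi_\nu$ by a minimizer of $F_\nu(\cdot,A)$ does not raise the energy and does not change the degree. So lemma 9 applies to some minimizing sequence. If $p\ge2$, lemma 8 gives $I_{n_1+n_2}<I_{n_1}+I_{n_2}$. By subadditivity $I_N<\sum I_{n_k}$, which is a contradiction. Hence $p=1$, and $U^1$ is a ground state of degree $N$. The strict inequalities now follow from lemma 8. ∎

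## 4 Consequences for the ground states

Let $J_n$ be the infimum of $G$ in degree $n$, and let $J_n^{rad}$ be the energy of an $n$-vortex. Since $m<\kappa$, we have $E(u,u,A)\le(1+\epsilon)G(u,A)$. Every ground state of degree $N$ therefore satisfies
$$G(\phi_1,A)\le I_N\le(1+\epsilon)J_N. \tag{4.1}$$

### 4.1 Loss of symmetry

**Theorem 3** *For every $\kappa>1$ there is $\epsilon_*(\kappa)>0$ with the following property. If (S1) holds and $\epsilon<\epsilon_*(\kappa)$, then for every $|N|\ge2$ and every ground state of degree $N$, the pair $(\phi_1,A)$ is not radial.*

*Proof.* By complex conjugation we may assume $N\ge2$. By (4.1), it is enough to prove that
$$\epsilon_*:=\inf_{n\ge2}J_n^{rad}/J_n-1$$
is positive. Each ratio is larger than $1$ by (GS), and $J_n\le nJ_1$. So it suffices to show that
$$J_1<\pi\kappa\le\liminf_{n\to\infty}J_n^{rad}/n .$$

For $\kappa=1$ the $1$-vortex satisfies $B=\sigma/2$ and has energy $\pi=\frac12\int|Du|^2+\int B^2$, see [11]. Rescale it by $x\mapsto\sqrt\kappa\,x$. Its energy for the parameter $\kappa$ is then $\frac12\int|Du|^2+\kappa\int B^2<\pi\kappa$, the integrals being those before rescaling.

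For the second inequality, we need only consider $n$-vortices with $G\le\pi\kappa n$. Fix $\delta\in(0,1)$ and define $r_*$ by $b(r_*)=\delta n$. The flux through $\mathbb D_{r_*}$ is $2\pi(1-\delta)n$. On this disc the energy density is at least
$$\frac{\delta^2n^2}{2r_*^2}f^2+\frac18(1-f^2)^2\ge c\min(1,\delta^2n^2/r_*^2).$$
For large $n$ this implies first $r_*^2\le Cn$, and then $\int_{\mathbb D_{r_*}}f^2\le C_\delta$. Since $\|B\|_2\le C\sqrt n$, we conclude that
$$G\ge\frac\kappa2\int_{\mathbb D_{r_*}}B(1-f^2)\ge\pi\kappa(1-\delta)n-C_\delta\sqrt n .$$
As $\delta$ is arbitrary, the proof is complete. ∎

### 4.2 Crystallization

**Theorem 4** *For every $N\ge2$ there is $\kappa_N$ with the following property. If $\kappa\ge\kappa_N$ and $0<m<1$, then as $\epsilon\to0$ all the ground states of degree $N$ satisfy the conclusions of theorem 1.*

We use two known facts about $G$.

- **(R)** Given $n_0$, for all large $\kappa$ the infimum $J_n$ is not attained when $2\le|n|\le n_0$, and every minimizer of degree one is radial (Rivière [18]). For large $\kappa$ the $1$-vortex is unique [1].
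- **(SS)** There is a universal constant $C$ such that, for large $\kappa$, a smooth pair with $|u|\to1$ at infinity and $G\le\kappa^{1/3}$ has degree at most $CG/\log\kappa$ in absolute value. This follows from the vortex ball construction [19, Theorem 4.1].

*Proof.* Take ground states of degree $N$ along a sequence $\epsilon\to0$. We show that, along a subsequence, they belong to $\mathcal N$. They then minimize $E$ on $\mathcal N$, and subsection 2.4 applies.

By (4.1) the pairs $v=(\phi_1,A)$ form a minimizing sequence for $G$, and $\phi_1$ minimizes $F_1(\cdot,A)$. Lemma 9 splits this sequence into minimizers of $G$ of degrees $n_1,\dots,n_p$.

The radial pair with $f=\min(\kappa r,1)$ and $b=(1-r^2)_+$ shows that $J_1\le\pi\log\kappa+C$. Since $J_{n_k}\le J_N\le NJ_1$, (SS) bounds $|n_k|$ by a number $n_0$ which depends only on $N$. By (R), for $\kappa\ge\kappa_N$ all the $n_k$ equal $\pm1$. Then $p\ge N$, while $pJ_1=J_N\le NJ_1$. Hence $p=N$, all $n_k=1$, and $G(v)\to NJ_1$.

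By (R) again, each piece is a translate of the unique $1$-vortex. Shifting the points $y_k$ to the centres of these vortices, we obtain configurations $Z$ with $R(Z)\to\infty$.

By lemmas 2 (i) and 9, there are gauges $\varphi_k$ on $\mathbb D_2(z_k)$ in which $\phi_1-u_Z\to0$ in $C^0\cap H^1$ and $A-A_Z\to0$ in $L^2$. Outside the discs $\mathbb D_1(z_k)$, the functions $\phi_1$ and $u_Z$ are bounded away from zero and have the same winding numbers. So on that region there is a gauge $\varphi_0$ in which $\phi_1/u_Z>0$. On the annuli, $\varphi_0-\varphi_k\to0$ modulo $2\pi$ in $C^0\cap H^1$. We interpolate between these gauges with the cut-offs $\chi_k$.

In the resulting gauge, $v-v_Z\to0$ in $L^2$ on the discs $\mathbb D_2(z_k)$. Outside them,
$$|\phi_1-u_Z|=\big||\phi_1|-|u_Z|\big|,\qquad A-A_Z=\frac{j(u_Z,A_Z)}{|u_Z|^2}-\frac{j_1}{|\phi_1|^2}.$$
These gauge invariant quantities tend to $0$ in $L^2$ on each annulus $\mathbb D_L(z_k)\setminus\mathbb D_2(z_k)$. Outside the discs $\mathbb D_L(z_k)$, their squares are bounded by a constant times the energy densities of $v$ and $v_Z$. The energy in this outer region is small for large $L$, because $G(v)\to NJ_1$ and because of lemma 2 (ii). Hence $\operatorname{dist}(v,Z)\to0$. ∎

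## 5 Appendix

*Proof of lemma 2.* (i) As in (4.1), $G(\phi_1,A)\le E(V)\le(1+\epsilon)J_1^{rad}$. By minimality we also have $F_2(\phi_2,A)\le F_2(\phi_1,A)\le C$. So the radial functions $\sigma_\nu$ are bounded in $H^1(\mathbb R^2)$, and $\sigma_\nu\le Cr^{-1/2}$.

Elliptic estimates give compactness in $C^\infty_{loc}$. By lower semicontinuity, the limit of $(\phi_1,A)$ is a $1$-vortex. The limit profiles solve (2.4) with $\epsilon=0$. For $\epsilon\ge0$ the profiles are nonnegative nontrivial solutions of linear equations. Hence $b>0$, $f_\nu>0$ for $r>0$, and $f_\nu'(0)>0$. The uniform lower bound on $f_\nu$ follows by compactness.

(ii) The field $B$ decreases to $0$, so $b$ decreases. Its limit is $0$ because the energy is finite. Fix $\lambda<1$. By (2.4),
$$b''-\frac{b'}r=(f_1^2+\epsilon f_2^2)b,\qquad\Big(-\Delta+\frac{m_\nu^2}2f_\nu(1+f_\nu)\Big)(1-f_\nu)=\frac{b^2f_\nu}{r^2}.$$
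Since $f_\nu\to1$ uniformly in $\epsilon$, the comparison principle gives
$$b\le Ce^{-\lambda r},\qquad\sigma_\nu\le Ce^{-\lambda\min(m_\nu,2)r}.$$
By (2.4), $B$ obeys the first bound and $f_\nu'$ the second. Finally $\mu_\nu=-(b\sigma_\nu)'/r$ and $j_1-j_2=(\sigma_2-\sigma_1)b\nabla\vartheta$. For $\lambda$ close to $1$ we obtain (ii), with $\gamma=\lambda\min(\kappa,1+m)$.

(iii) The following argument is valid for $\epsilon\ge0$. We first show that $f_2\le f_1$. The ratio $g=f_2/f_1$ tends to $1$ at infinity and satisfies
$$(rf_1^2g')'=\tfrac12rf_1f_2(\kappa^2\sigma_1-m^2\sigma_2).$$
The right-hand side is positive where $r>0$ and $g>1$. Suppose that $g$ had a maximum larger than $1$, possibly at $r=0$. There $rf_1^2g'$ would vanish, and $g$ would increase just afterwards. This is absurd.

Next we prove that $p:=rf_2'/f_2$ is larger than $b$. This is an analogue of [7, Proposition 1]. Put
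$$k=B-\frac{m^2}2\sigma_2,\qquad\mathcal E=\exp\int_1^r(p+b)\frac{dt}t,\qquad y=\mathcal E\,(p-b).$$
Then $y(0)=0$ and $k(\infty)=0$. From (2.4), $f_2\le f_1$ and $m<1$ we get
$$y'=r\mathcal Ek,\qquad k'=\frac{m^2f_2^2}r(p-b)-\big(f_1^2+(\epsilon-m^2)f_2^2\big)\frac br<\frac{m^2f_2^2}{r\mathcal E}\,y .$$
Suppose that $y(r_1)\le0$ for some $r_1>0$. The minimum of $y$ on $[0,r_1]$ is then attained at some $r_2>0$, where $y\le0$ and $y'\le0$. So $k(r_2)\le0$ and $k'(r_2)<0$. By the two relations above, $y$ and $k$ are negative and decreasing on $(r_2,\infty)$. This contradicts $k(\infty)=0$.

It follows that
$$f_2^2(1-\theta)=2\int_0^rf_2^2(p-b)\frac{dt}t>0 .$$
For $r\ge1$ the right-hand side is at least its value at $r=1$. By compactness and the case $\epsilon=0$, that value is at least $c$. The decay estimate follows from $\theta'=2b/r-2\theta f_2'/f_2$ and (ii). ∎

*Proof of lemma 4.* Let $\operatorname{dist}(v,Z^0)<r_0$ with $R(Z^0)>R_0+2$. We minimize $\|v^\varphi-v_Z\|_2$ over $\varphi\in H^1_{loc}$ and over $Z$ with $\max|z_k-z_k^0|\le1$. Along a minimizing sequence $\varphi$ is bounded in $H^1_{loc}$, modulo constants in $2\pi\mathbb Z$. So the minimum is attained.

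At a minimum point $\||u_Z|-|u_{Z^0}|\|_2<2r_0$. If $r_0$ is small, lemma 2 (i) shows that this excludes $|z_k-z_k^0|=1$. Hence $Z$ is an interior point.

Let $w=v^\varphi-v_Z$, so that $\|w\|_2<r_0$. Varying $\varphi$ gives
$$\operatorname{div}a=\langle iu_Z,\xi\rangle. \tag{5.1}$$
Since $\operatorname{curl}a\in L^2$, we get $a\in H^1$, and then $D_{A_Z}\xi\in L^2$.

Now move $z_k$ to $z_k+te$, and apply to $v_Z$ the gauge transformation $\int_0^te\cdot A_k(\cdot-se)\,ds$. The resulting curve is differentiable in $L^2$. Its derivative at $t=0$ gives
$$w\perp\Big((e\cdot Du_k)\prod_{l\ne k}u_l,\ B_ke^\perp\Big)\qquad\text{for all }k\text{ and }e. \tag{5.2}$$

In the expansion of $G(v_Z+w)$ the quartic terms are nonnegative. By the diamagnetic and Ladyzhenskaya inequalities, the cubic terms are bounded by $C\|w\|_4^2\|w\|_{v_Z}\le Cr_0\|w\|_{v_Z}^2$. By (5.1), the quadratic term is $\frac12Q_{v_Z}(w)$. It is thus enough to show that (5.1) and (5.2) imply $Q_{v_Z}(w)\ge c\|w\|_{v_Z}^2$, for $\epsilon$ small and $R$ large.

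An integration by parts gives, for $v=(u,A)$,
$$Q_v(w)=\|w\|_v^2+(\kappa^2-1)\int\langle u,\xi\rangle^2+K_v(w),$$
$$K_v(w)=\int4a\cdot\langle iDu,\xi\rangle-(1-|u|^2)\Big(|w|^2+\frac{\kappa^2}2|\xi|^2\Big).$$
Suppose by contradiction that, along a sequence, $\epsilon\to0$, $R\to\infty$, $\|w\|_{v_Z}=1$ and $\limsup Q_{v_Z}(w)\le0$. On $\mathbb D_{R/2}(z_k)$ we gauge away the phases of the other vortices. Along a subsequence, $v_Z(\cdot+z_k)$ converges in $C^1_{loc}$ to a $1$-vortex $v^0$, and $w(\cdot+z_k)$ converges weakly in $H^1_{loc}$ to some $w^k$ with $\|w^k\|_{v^0}\le1$. By (5.1) and (5.2), each $w^k$ satisfies the constraints in (GS).

The coefficients of $K_{v_Z}$ decay uniformly away from the points $z_k$. Hence $K_{v_Z}(w)\to\sum K_{v^0}(w^k)$. The other terms are nonnegative and lower semicontinuous, so $\sum Q_{v^0}(w^k)\le0$. By (GS), all the $w^k$ vanish. Then $K_{v_Z}(w)\to0$ and $\liminf Q_{v_Z}(w)\ge1$, which is a contradiction. ∎

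*Proof of lemma 9.* Take two normalized configurations and translate one of them to infinity. Then $\int BB'$ and all the terms of (2.3) tend to $0$. This proves subadditivity.

Along the minimizing sequence, $|\phi_1|$ is uniformly Hölder continuous by the $H^2$ estimate of section 2. The unit disc around a point where $|\phi_1|\le1/2$ therefore carries an energy at least $c$. So these points are covered by a bounded number of discs of radius $2$, centred at some of them. Passing to a subsequence and grouping the centres which stay at bounded distance, we obtain $L$ and $y_1,\dots,y_p$, with $|\phi_1(y_k)|\le1/2$.

The same estimate gives limits $U^k$, with locally uniform convergence of $\phi_\nu$. The degree $n_k$ of $U^k$ is the winding number of its first component on $\partial\mathbb D_{L}$. Hence $\sum n_k=N$. By lower semicontinuity and subadditivity,
$$I_N\ge\sum E(U^k)\ge\sum I_{n_k}\ge I_N .$$
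So each $U^k$ is a ground state. Finally $E(U^k)>0=I_0$, which shows that $n_k\ne0$. The proof for $G$ is identical. ∎
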